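\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On integral apartments in Steinberg modules of Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\newcommand{\St}{{\rm St}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\maketitle

\footnote[0]{MSC Classification 11F75, 20E42, 20G30

Keywords: Chevalley group, Steinberg module, Iwahori subgroup, modular symbol}

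\begin{abstract} Let $G$ be a simply connected Chevalley group of rank $r$, let $R$ be a Euclidean domain with field of fractions $K$. We prove that the Steinberg module of $G(K)$ is generated by the $G(R)$-translates of one apartment, and already by its translates under a congruence subgroup of Iwahori type. This settles the types $E_8$, $F_4$ and $G_2$, which had been left open by T\'oth. Our argument is the same for all types. We then turn to the ring of integers $R$ of a number field $K$ of class number $h$. We show that the rational cohomology of $G(R)$ in its virtual cohomological dimension has dimension at least $(h-1)^r$, and exactly $(h-1)^r$ if $K$ is not imaginary quadratic.
\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $R$ be a Dedekind domain with field of fractions $K$. Let $G$ be the simply connected Chevalley group scheme attached to a reduced root system $\Phi$ of rank $r\ge1$. Fix a split maximal torus $T$ and a Borel subgroup $B=TU$. They determine the Weyl group $W$, the positive roots $\Phi^+$, the simple roots $\Delta$ and, for $\alpha\in\Delta$, a parabolic subgroup $P_\alpha\supset B$ of semisimple rank one. The Steinberg module
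$$\St=\St(K)={\rm ker}\Big(\Z[G(K)/B(K)]\longrightarrow\bigoplus_{\alpha\in\Delta}\Z[G(K)/P_\alpha(K)]\Big)$$
is the top reduced homology group of the Tits building. It contains the class
$$A=\sum_{w\in W}(-1)^{\ell(w)}wB$$
of the standard apartment, and by the Solomon--Tits theorem the $uA$ with $u\in U(K)$ form a basis. We call the $gA$ with $g\in G(R)$ the {\it integral apartment classes}. Do they generate $\St$? The question matters because of the duality theorem of Borel and Serre \cite{bs}. If $R$ is the ring of integers of a number field and $\nu$ is the virtual cohomological dimension of $G(R)$, this theorem identifies the top cohomology of a subgroup $\Gamma\subset G(R)$ of finite index with a space of coinvariants:
\begin{gather}H^\nu(\Gamma,\Q)\cong\St_\Gamma\otimes\Q.\label{dual}\end{gather}
(No orientation character intervenes, since $G(K\otimes{\mathbb R})$ is connected.)

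For $\SL_2(\Z)$ the answer is yes, by Manin's continued fraction trick. For Euclidean $R$, a positive answer was given by Ash and Rudolph \cite{ar} for $\SL_n$, by Gunnells \cite{gun} for ${\rm Sp}_{2n}$, and by T\'oth \cite{toth} for all types other than $E_8$, $F_4$ and $G_2$, the three types without a minuscule weight. With the same three exceptions, Br\"uck, Santos Rego and Sroka \cite{bss} deduced $H^\nu(G(R),\Q)=0$ for Euclidean number rings; for $\SL_n$ this is due to Lee and Szczarba \cite{ls}. As far as we know, the three exceptional types have remained open. Our first result (Theorem \ref{gener}) removes the restriction.\\

{\bf Theorem A:} {\it If $R$ is Euclidean then, for every $\Phi$, the integral apartment classes generate $\St$. Moreover, let $\p$ be a maximal ideal for which $R^\times\to(R/\p)^\times$ is onto, and let $I\subset G(R)$ be the preimage of $B(R/\p)$. Then $\St=\Z[I]\,A$.}\\

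The idea comes from Grosse-Kl\"onne's work \cite{gk} on $p$-adic groups. He embeds the smooth Steinberg representation into the space of functions on an Iwahori subgroup, by evaluating on the Iwahori translates of a single apartment. The second statement of Theorem A is a global form of this: it says that $\phi\mapsto(i\mapsto\phi(iA))$ embeds ${\rm Hom}(\St,L)$ into the space of $L$-valued functions on $I$, for any abelian group $L$. Passing from $G(R)$ to $I$ is what makes the proof work. An Iwahori subgroup treats all nodes of the affine Dynkin diagram alike, and a computation in $\SL_2$ for each node shows that $\Z[I]\,A$ contains all apartment classes which are integral away from $\p$ (Proposition \ref{local}). So $\p$ may be inverted at no cost. This creates new units, and the Euclidean algorithm supplies a next prime to invert. Treating the primes one at a time, with residues represented by products of earlier primes, is the device by which Tate computed $K_2(\Q)$; see \cite{bt}.

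Reduction modulo $\p$ now gives the following (Corollary \ref{coinv}).\\

{\bf Corollary B:} {\it Let $R$ be a Euclidean number ring. Then $H^\nu(G(R),\Q)=0$ for every $\Phi$. For $\p$ as in Theorem A, the top rational cohomology of the principal congruence subgroup of level $\p$ is the Steinberg representation of the finite group $G(R/\p)$.}\\

For instance $H^{120}(E_8(\Z),\Q)=0$, while at the levels $2$ and $3$ the dimensions are $2^{120}$ and $3^{120}$. The case of level $3$ in $\SL_n(\Z)$ is in \cite{ls}; for later work on prime levels in $\SL_n$ see \cite{mpp} and \cite{pal}.

Next let $R$ be an arbitrary number ring, of class number $h$. Church, Farb and Putman \cite{cfp} discovered the bound $\dim H^\nu(G(R),\Q)\ge(h-1)^r$ for $G=\SL_n$, and they proved vanishing if $h=1$ and $K$ has a real place. Br\"uck and Himes \cite{bh} obtained the same lower bound for ${\rm Sp}_{2n}$. We prove it in all types and show that it is sharp (Proposition \ref{lower}, Theorem \ref{upper}).\\

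{\bf Theorem C:} {\it For every number ring $R$ and every $\Phi$ we have
$$\dim H^\nu(G(R),\Q)\ge(h-1)^r.$$
Equality holds if $K$ is not imaginary quadratic.}\\

Here we adapt a second feature of \cite{gk}, the sorting of functions according to subsets $D\subset\Phi$. An invariant linear form on $\St$, evaluated on the translates of $A$, is a function on the adelic points of $G$. If $R^\times$ is infinite, a theorem of Serre on $\SL_2$ splits this function, for each root $\alpha$, into a part invariant under the root subgroup $U_\alpha$ and a part invariant under $U_{-\alpha}$. Testing different roots at different primes makes these splittings compatible, and we obtain components indexed by sets $D$ of roots. The local argument behind Theorem A then shows that each component is determined by a single value.

Finally we have a converse to Theorem A (Corollary \ref{class}). For $\SL_n$ it is due to \cite{cfp} and to Miller, Patzt, Wilson and Yasaki \cite{mpwy}.\\

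{\bf Corollary D:} {\it Assume the generalized Riemann hypothesis. For a number ring $R$ and any $\Phi$, the integral apartment classes generate $\St$ if and only if $R$ is Euclidean.}\\

This is the only conditional statement in the paper. We do not determine the top cohomology over non-Euclidean imaginary quadratic rings; there the inequality in Theorem C can be strict \cite{mpwy}.

\tableofcontents

\section{Root subgroups}
\label{rootsec}

This section contains the two tools common to Theorems A and C: a relation between three apartments (Lemma \ref{three}) and a descent procedure for a discretely valued field (Proposition \ref{fold}).

Let $K$ be any field. Our reference for Chevalley groups is \cite{st}. For $\alpha\in\Phi$ let $\varphi_\alpha:\SL_2\to G$ be the usual homomorphism, so that
$$\varphi_\alpha\mat{1}{c}{0}{1}=x_\alpha(c),\qquad\varphi_\alpha\mat{1}{0}{c}{1}=x_{-\alpha}(c),\qquad\varphi_\alpha\mat{c}{0}{0}{c^{-1}}=\alpha^\vee(c).$$
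Write $U_\alpha$ for the image of $x_\alpha$. The $U_\alpha(K)$ generate $G(K)$. The elements
$$n_\alpha(c)=x_\alpha(c)x_{-\alpha}(-c^{-1})x_\alpha(c),\qquad n_\alpha=n_\alpha(1)$$
lie in the normalizer $N$ of $T$ and lift the reflection $s_\alpha$. We have
\begin{gather}n_\alpha(c)\,x_\beta(b)\,n_\alpha(c)^{-1}=x_{s_\alpha\beta}(\pm c^{-\langle\beta,\alpha^\vee\rangle}b),\label{conj}\end{gather}
with the same sign for $\beta$ and for $-\beta$. Elements of $W$ will be represented in $N(\Z)$. The group $N(K)$ acts on $A$ through the sign character of $W$.

Let $\Z[\PP^1(K)]_0$ be the group of divisors of degree zero on the set $\PP^1(K)=K\cup\{\infty\}$. The relation (\ref{rel}) below goes back to Steinberg \cite{st57}.

\begin{lem}\label{three} For $\alpha\in\Phi$ there is a homomorphism $\iota_\alpha:\Z[\PP^1(K)]_0\to\St$ with $\iota_\alpha([\infty]-[0])=A$. It is equivariant for $\SL_2(K)$, acting on $\St$ through $\varphi_\alpha$, and for $T(K)$, acting on $\PP^1(K)$ by $c\mapsto\alpha(t)c$. For $c\in K^\times$ we have
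\begin{gather}A=x_\alpha(c)A+x_{-\alpha}(c^{-1})A.\label{rel}\end{gather}
\end{lem}

{\sc Proof:} If $w^{-1}\alpha\in\Phi^+$ then the upper triangular matrices in $\SL_2(K)$ fix $wB$. Hence there is an $\SL_2(K)$-equivariant map $\iota_w:\PP^1(K)\to G(K)/B(K)$ with $\iota_w(\infty)=wB$. It satisfies $\iota_w(c)=x_\alpha(c)s_\alpha wB$ for $c\in K$, so it is also $T(K)$-equivariant. Put $\iota_\alpha=\sum(-1)^{\ell(w)}\iota_w$, summing over these $w$. Then $\iota_\alpha([\infty]-[0])=A$. The translates of $[\infty]-[0]$ span $\Z[\PP^1(K)]_0$, so this group is mapped into $\St$. Finally, (\ref{rel}) is the image of $[\infty]-[0]=([\infty]-[c])+([c]-[0])$.\hfill$\Box$\\

Now suppose that $K$ carries a discrete valuation, with valuation ring $\OO$, prime element $\pi$ and residue field $k$. We require neither completeness of $K$ nor finiteness of $k$. Let $\II\subset G(\OO)$ be the preimage of $B(k)$.

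An affine root is a pair $a=(\alpha,m)\in\Phi\times\Z$. It is positive if $m>0$, or if $m=0$ and $\alpha\in\Phi^+$. Put
$$x_a(c)=x_\alpha(\pi^mc),\qquad n_a=n_\alpha(\pi^m).$$
For positive $a$ we have $x_a(\OO)\subset\II$. By (\ref{conj}), conjugation by $n_a^{\pm1}$ carries $x_{a'}(\OO)$ to $x_{s_aa'}(\OO)$, where $s_a(\beta,j)=(s_\alpha\beta,j-m\langle\beta,\alpha^\vee\rangle)$. The simple affine roots are the $(\alpha,0)$ with $\alpha\in\Delta$ and the $(-\theta,1)$ with $\theta$ the highest root of an irreducible component of $\Phi$. Their reflections generate the affine Weyl group, and for simple $a$ the reflection $s_a$ permutes the positive affine roots different from $a$.

The next lemma is part of the theory of Iwahori and Matsumoto \cite{im}. We give the proof because of our weak assumptions on $K$.

\begin{lem}\label{iwa} (a) Let $a$ be a simple affine root and let ${\mathcal C}\subset\OO$ map onto $k$. Then $\II n_a\subset\bigcup_{c\in{\mathcal C}}x_a(c)n_a\II$.\\
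(b) The group $G(K)$ is generated by $\II$ and the $n_a$ with $a$ simple.
\end{lem}

{\sc Proof:} (a) Write $a=(\alpha,m)$ and let $i\in\II$. Let $U^-$ be opposite to $U$. The reduction of $i$ lies in both open cells $UTU^-$ and $U^-TU$. As $\OO$ is local, $i$ is an $\OO$-point of both, and its $U^-$-component is trivial modulo $\pi$. Use the first cell if $\alpha\in\Phi^+$ and the second one otherwise, and order the roots so that $\alpha$ comes first. This gives $i=x_a(c_0)i'$ with $c_0\in\OO$, where $i'$ is a product of elements of $T(\OO)$ and of groups $x_{a'}(\OO)$ with $a'\ne a$ positive. Choose $c\in{\mathcal C}$ congruent to $c_0$. Then $x_a(c_0-c)\in x_{(\alpha,m+1)}(\OO)$, so $x_a(c)^{-1}i$ is a product of the same kind as $i'$. Conjugation by $n_a^{-1}$ keeps each of its factors in $\II$.

(b) Every affine root is conjugate to a positive one under the affine Weyl group. So the subgroup in question contains all $x_{a'}(\OO)$, hence all $U_\alpha(K)$.\hfill$\Box$\\

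\begin{pro}\label{fold} Let $\Lambda\subset K^\times$ be a subgroup containing $-1$ and $\pi$ such that $\Lambda\cap\OO^\times$ maps onto $k^\times$. Let $N_\Lambda$ be the group generated by the $n_\alpha(c)$ with $\alpha\in\Phi$ and $c\in\Lambda$. There are subsets
$$N_\Lambda\II=\Omega_0\subset\Omega_1\subset\Omega_2\subset\ldots$$
with union $G(K)$ and with the following property. For $l\ge1$ and $g\in\Omega_l-\Omega_{l-1}$ there exist $\beta\in\Phi$ and $b\in\Lambda$ such that
$$x_\beta(b)g\in\Omega_{l-1}\qquad\mbox{and}\qquad x_{-\beta}(b^{-1})g\in\Omega_{l-1}.$$
\end{pro}

{\sc Proof:} Let $Y_l$ be the union of all sets $\II n_{a_1}\II\cdots n_{a_j}\II$ with $0\le j\le l$ and $a_1,\ldots,a_j$ simple. Put $\Omega_l=N_\Lambda Y_l$. Since $n_a^{-1}\in n_a\II$, these sets exhaust $G(K)$ by Lemma \ref{iwa}(b).

Let $g\in\Omega_l-\Omega_{l-1}$. By Lemma \ref{iwa}(a) we can write
$$g=n\,x_a(c)\,n_a\,g'$$
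with $n\in N_\Lambda$, with $a=(\alpha,m)$ simple, $c\in(\Lambda\cap\OO^\times)\cup\{0\}$ and $g'\in Y_{l-1}$. As $n_a\in N_\Lambda$ and $g\notin\Omega_{l-1}$, we have $c\ne0$. Put $d=\pi^mc\in\Lambda$. Then
\begin{align*}x_\alpha(-d)\,x_a(c)n_a&=n_a\ \in\ N_\Lambda,\\
x_{-\alpha}(-d^{-1})\,x_a(c)n_a&=x_\alpha(-d)n_\alpha(d)n_a=x_a(-c)\alpha^\vee(-c)\ \in\ \II.\end{align*}
Therefore both $nx_\alpha(-d)n^{-1}$ and $nx_{-\alpha}(-d^{-1})n^{-1}$ move $g$ into $\Omega_{l-1}$. By (\ref{conj}) these two elements are $x_\beta(b)$ and $x_{-\beta}(b^{-1})$ for some $\beta\in\Phi$ and $b\in\Lambda$.\hfill$\Box$

\section{Translates by an Iwahori subgroup}
\label{iwasec}

Let $R$ be a principal ideal domain with field of fractions $K$. For a ring $R\subset R'\subset K$ put $M(R')=\Z[G(R')]\,A\subset\St$. Thus $M(K)=\St$.\\

{\bf Definition:} A prime element $\pi$ of $R$ is {\it small} if $R^\times\to(R/\pi)^\times$ is surjective.

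\begin{pro}\label{local} Let $\pi$ be small and let $I\subset G(R)$ be the preimage of $B(R/\pi)$. Then
$$\Z[I]\,A=M(R)=M(R[1/\pi]).$$
\end{pro}

{\sc Proof:} We apply Proposition \ref{fold} with $\OO=R_{(\pi)}$ and $\Lambda=R[1/\pi]^\times$. Note that $N_\Lambda\subset G(R[1/\pi])$. Since $R=\OO\cap R[1/\pi]$ we have $I=\II\cap G(R[1/\pi])$.

It suffices to show that $g^{-1}A\in\Z[I]\,A$ for all $g\in G(R[1/\pi])\cap\Omega_l$. We use induction on $l$. If $l=0$ then $g=ni$ with $n\in N_\Lambda$ and $i\in\II$. Here $i$ lies in $G(R[1/\pi])$, hence in $I$, and $g^{-1}A=\pm i^{-1}A$. If $l\ge1$ and $g\notin\Omega_{l-1}$, take $\beta$ and $b$ as in Proposition \ref{fold}. Relation (\ref{rel}) with $c=-b$ gives
$$g^{-1}A=(x_\beta(b)g)^{-1}A+(x_{-\beta}(b^{-1})g)^{-1}A.$$
As $b$ is a unit of $R[1/\pi]$, the induction hypothesis applies to both terms.\hfill$\Box$\\

We call $R$ Euclidean if there is a map $\lambda$ from $R-\{0\}$ to a well-ordered set such that, for $b\ne0$, each non-zero class in $R/b$ contains an element $\rho$ with $\lambda(\rho)<\lambda(b)$. For a set ${\mathcal P}$ of prime elements let $R_{\mathcal P}$ be the ring obtained from $R$ by inverting them. The following observation is essentially Motzkin's \cite{mot}.

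\begin{lem}\label{small} If $R$ is Euclidean and $R_{\mathcal P}\ne K$, then some prime element of $R$ is a small prime element of $R_{\mathcal P}$.
\end{lem}

{\sc Proof:} Among the non-zero elements of $R$ which are not units in $R_{\mathcal P}$ choose $b$ with $\lambda(b)$ minimal. It has a prime factor $\pi$ which is not a unit in $R_{\mathcal P}$, and then $R/\pi=R_{\mathcal P}/\pi$. An element of $R$ prime to $\pi$ is congruent modulo $b$, hence modulo $\pi$, to some $\rho\ne0$ with $\lambda(\rho)<\lambda(b)$. By minimality, $\rho$ is a unit in $R_{\mathcal P}$.\hfill$\Box$\\

\begin{satz}\label{gener} If $R$ is Euclidean then $\St=M(R)$. For every small prime element $\pi$ of $R$, with $I$ as in Proposition \ref{local}, we have $\St=\Z[I]\,A$.
\end{satz}

{\sc Proof:} Consider the sets ${\mathcal P}$ with $M(R_{\mathcal P})=M(R)$. The union of a chain of such sets is again one, because a point of $G$ involves only finitely many denominators. Let ${\mathcal P}$ be maximal. If $R_{\mathcal P}\ne K$, then Lemma \ref{small} and Proposition \ref{local}, applied to $R_{\mathcal P}$, allow us to enlarge ${\mathcal P}$. Hence $R_{\mathcal P}=K$ and $M(R)=M(K)=\St$. The second statement follows from Proposition \ref{local} applied to $R$.\hfill$\Box$\\

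In view of (\ref{dual}), the next result contains Corollary B.

\begin{kor}\label{coinv} Let $R$ be Euclidean.\\
(a) We have $\St_{G(R)}=0$.\\
(b) Let $\pi$ be small, let $k=R/\pi$ and let $\Gamma$ be the kernel of $G(R)\to G(k)$. Then $\St_\Gamma\cong\St(k)$ as $G(R)$-modules.
\end{kor}

{\sc Proof:} (a) By Theorem \ref{gener} the class $[A]$ generates the coinvariants. Relation (\ref{rel}) with $c=1$ says $[A]=2[A]$.

(b) The schemes $G/B$ and $G/P_\alpha$ are projective, so their $K$-points can be reduced modulo $\pi$. This yields a $G(R)$-equivariant map $\St_\Gamma\to\St(k)$ which respects the classes $A$. Let ${\mathcal U}\subset U(R)$ map bijectively to $U(k)$. As $\pi$ is small, $T(R)\to T(k)$ is onto, and so $I=\Gamma\,{\mathcal U}\,T(R)$. By Theorem \ref{gener} the $uA$ with $u\in{\mathcal U}$ generate $\St_\Gamma$. Their images form a basis of $\St(k)$.\hfill$\Box$\\

{\bf Remarks:} (a) Lemma \ref{small} with ${\mathcal P}=\emptyset$ shows that a Euclidean domain which is not a field has a small prime element. For $\Z$ one may take $2$ or $3$, for a polynomial ring $k[t]$ one may take $t$.

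(b) Let $G'$ be any split semisimple group scheme with root system $\Phi$. It has the same building as $G$, and $G(R)$ maps to $G'(R)$. So the first statement of Theorem \ref{gener} holds for $G'$ too. For a number ring, the map $G(R)\to G'(R)$ has finite kernel and image of finite index, so the vanishing statement in Corollary B carries over by transfer.

\section{Ideal classes of chambers}
\label{classec}

{\it From now on $R$ is the ring of integers of a number field $K$.} Let $C$ be its class group, written additively, and let $h=|C|$. By a prime we mean a maximal ideal $\p$ of $R$. Its valuation is $v_\p$ and its local ring is $R_{(\p)}$.

The cocharacter group $X_*$ of $T$ has the basis $\{\alpha^\vee\,|\,\alpha\in\Delta\}$, because $G$ is simply connected. By the Iwasawa decomposition, each $g\in G(K)$ lies in $G(R_{(\p)})\,t\,U(K)$ for some $t\in T(K)$. The element $H_\p(g)=v_\p(t)\in X_*$ is well defined, and it is zero for almost all $\p$. Put
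$${\rm cl}(g)=\sum_\p H_\p(g)\otimes[\p]\ \in\ X_*\otimes C\cong C^\Delta.$$
This depends only on the double coset $G(R)gB(K)$. Write $e^y$ for the basis element of the group ring $\Z[X_*\otimes C]$ given by $y$. Then $gB\mapsto e^{{\rm cl}(g)}$ induces a homomorphism
$$\kappa:\St_{G(R)}\longrightarrow\Z[X_*\otimes C].$$

\begin{pro}\label{lower} For every family $(c_\alpha)_{\alpha\in\Delta}$ in $C$, the product $\prod_{\alpha\in\Delta}(e^{\alpha^\vee\otimes c_\alpha}-1)$ lies in the image of $\kappa$. In particular, $\dim(\St_{G(R)}\otimes\Q)\ge(h-1)^r$.
\end{pro}

{\sc Proof:} Each ideal class contains infinitely many primes. Choose distinct primes $\p_\alpha$ with $[\p_\alpha]=-c_\alpha$. Fix a closed embedding of $G$ into some $\SL_n$ over $\Z$, and let $d$ bound the degrees of the entries of the matrices $x_{-\alpha}(b)$ as polynomials in $b$. By the approximation theorem there are $b_\alpha\in K$, integral outside $\p_\alpha$, with
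$$v_{\p_\alpha}(b_\alpha)=-1,\qquad v_{\p_\beta}(b_\alpha)\ge2d\quad\mbox{for }\beta\ne\alpha.$$
Fix an ordering of $\Delta$. For $J\subset\Delta$ put $g_J=\prod_{\alpha\in J}x_{-\alpha}(b_\alpha)$, and consider
$$\xi=\sum_{J\subset\Delta}(-1)^{r-|J|}g_JA\ \in\ \St.$$

We compute $H_\p(g_Jw)$ for $w\in W$. It vanishes unless $\p=\p_\alpha$ with $\alpha\in J$. In that case the other factors of $g_J$ are congruent to $1$ modulo $\p^{2d}$, so they remain integral after conjugation by $x_{-\alpha}(b_\alpha)$. Hence $g_J\in G(R_{(\p)})x_{-\alpha}(b_\alpha)$, and with $\gamma=w^{-1}\alpha$ we get $H_\p(g_Jw)=H_\p(x_{-\gamma}(\pm b_\alpha))$. This is $0$ if $\gamma$ is negative. If $\gamma$ is positive it is $-\gamma^\vee$, because
$$\mat{1}{0}{b}{1}=\mat{b^{-1}}{-1}{1}{0}\mat{b}{1}{0}{b^{-1}}.$$
Put $y_{\alpha,w}=w^{-1}\alpha^\vee\otimes c_\alpha$ if $w^{-1}\alpha\in\Phi^+$, and $y_{\alpha,w}=0$ otherwise. We have found ${\rm cl}(g_Jw)=\sum_{\alpha\in J}y_{\alpha,w}$, so
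$$\kappa(\xi)=\sum_{w\in W}(-1)^{\ell(w)}\prod_{\alpha\in\Delta}(e^{y_{\alpha,w}}-1).$$
If $w\ne1$ then $w^{-1}\alpha$ is negative for some $\alpha\in\Delta$, and the product vanishes. The term for $w=1$ is the required element. The $(h-1)^r$ products in which all $c_\alpha$ are non-zero are linearly independent.\hfill$\Box$\\

We shall use two known results. By Cohn \cite{cohn}, if $K$ is imaginary quadratic and ${\rm GL}_2(R)$ is generated by elementary and diagonal matrices, then $R$ is Euclidean. By Weinberger \cite{wei}, the generalized Riemann hypothesis implies that $R$ is Euclidean if $h=1$ and $R^\times$ is infinite.

\begin{kor}\label{class} Suppose that the integral apartment classes generate $\St$. Then $h=1$. If $K$ is imaginary quadratic, or if the generalized Riemann hypothesis holds, then $R$ is Euclidean.
\end{kor}

{\sc Proof:} The proof of Corollary \ref{coinv}(a) gives $\St_{G(R)}=0$, so $h=1$ by Proposition \ref{lower}. By the two results just quoted, it remains to show that the subgroup $E\subset{\rm GL}_2(R)$ generated by elementary and diagonal matrices is the whole group.

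Fix $\alpha\in\Delta$. Discarding all chambers outside $P_\alpha(K)/B(K)=\PP^1(K)$ defines a $P_\alpha(K)$-equivariant map $\sigma:\St\to\Z[\PP^1(K)]_0$. It sends $A$ to $[\infty]-[0]$, so it is onto. Let $g\in G(R)$ with $\sigma(gA)\ne0$. Then $gw\in P_\alpha(K)\cap G(R)=P_\alpha(R)$ for some $w\in W$, and $\sigma(gA)=\pm gw([\infty]-[0])$. The group $P_\alpha(R)$ acts on $\PP^1(K)$ through ${\rm PGL}_2(R)={\rm GL}_2(R)/R^\times$. It follows that the graph on $\PP^1(K)$ whose edges are the ${\rm GL}_2(R)$-translates of $\{\infty,0\}$ is connected. The neighbours of $\infty$ are the points of $R$, and they lie in the orbit $E\infty$. Hence $E$ is transitive on $\PP^1(K)$. It also contains the stabilizer of $\infty$ in ${\rm GL}_2(R)$.\hfill$\Box$

\section{Top cohomology for infinite unit groups}
\label{topsec}

{\it In this section we assume that $R^\times$ is infinite.} We need this only for the following theorem of Serre \cite{ser}: every subgroup of finite index in $\SL_2(R)$ has finite abelianization.

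Let $\Af$ be the ring of finite adeles of $K$ and let $\widehat R=\prod_\p\widehat R_\p\subset\Af$. Put $X=G(\Af)/G(\widehat R)$, with base point $o$. For a finite set $S$ of primes let $K_S=\prod_{\p\in S}K_\p$ and $X_S=G(K_S)o$. The support of $x\in X$ is the smallest $S$ with $x\in X_S$. By strong approximation, $G(K)$ acts transitively on $X$, and the stabilizer of $o$ is $G(R)$. So a $G(R)$-invariant homomorphism $\phi:\St\to\C$ defines a function
$$F:X\longrightarrow\C,\qquad F(go)=\phi(g^{-1}A)\quad\mbox{for }g\in G(K).$$
This function determines $\phi$. It satisfies
\begin{gather}F(nx)=(-1)^{\ell(w)}F(x)\qquad\mbox{for }n\in N(K)\mbox{ with image }w\in W.\label{sign}\end{gather}

\begin{lem}\label{rankone} For each $\alpha\in\Phi$, the function $F$ is the sum of a $T(K)U_\alpha(\Af)$-invariant function and a $T(K)U_{-\alpha}(\Af)$-invariant function.
\end{lem}

{\sc Proof:} For $x=go$ with $g\in G(K)$ define $m_x:\Z[\PP^1(K)]_0\to\C$ by $m_x(z)=\phi(g^{-1}\iota_\alpha(z))$. By Lemma \ref{three} we have $m_{\gamma x}(\gamma z)=m_x(z)$ for $\gamma$ in $\SL_2(K)$ or in $T(K)$. There is a function $\mu_x$ on $\PP^1(K)$, unique up to an additive constant, with $m_x([c]-[c'])=\mu_x(c)-\mu_x(c')$.

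Some congruence subgroup $\Gamma\subset\SL_2(R)$ fixes $x$. For $\gamma\in\Gamma$ the function $\mu_x\circ\gamma-\mu_x$ is constant. These constants form a homomorphism $\Gamma\to\C$, which is zero by Serre's theorem. As $\Gamma$ has finitely many orbits on $\PP^1(K)$, the set of values of $\mu_x$ is finite. We fix the additive constant by asking that the elements of this set have sum zero. With this normalization we get $\mu_{\gamma x}(\gamma c)=\mu_x(c)$ for all $\gamma$ in $\SL_2(K)$ or in $T(K)$.

Now $F(x)=\mu_x(\infty)-\mu_x(0)$. As functions of $x$, the two terms are invariant under $T(K)U_\alpha(K)$ and $T(K)U_{-\alpha}(K)$, respectively. Since $K$ is dense in $\Af$ and stabilizers are open, $U_{\pm\alpha}(K)$ and $U_{\pm\alpha}(\Af)$ have the same orbits on $X$.\hfill$\Box$\\

Let $\psi$ run through the characters of $T(\Af)/T(K)$ with open kernel. A function $f$ on $X$ has {\it type $\psi$} if $f(tx)=\psi(t)f(x)$ for all $t\in T(\Af)$. Open subgroups of $T(\Af)/T(K)$ have finite index. So a $T(K)$-invariant function $f$ has an expansion $f=\sum_\psi f^\psi$, finite at each point, where $f^\psi(x)$ is the mean value of $t\mapsto\psi(t)^{-1}f(tx)$. The passage to $f^\psi$ preserves invariance under $U_\alpha(\Af)$. Hence Lemma \ref{rankone} gives, for every $\alpha\in\Phi$,
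\begin{gather}F^\psi=F'+F''\quad\mbox{with }F',F''\mbox{ of type }\psi,\mbox{ invariant under }U_\alpha(\Af),\ U_{-\alpha}(\Af)\mbox{ respectively.}\label{split}\end{gather}

Fix $\psi$. Put $\psi_\alpha=\psi\circ\alpha^\vee$ and
$$\Sigma=\Sigma_\psi=\{\alpha\in\Phi\,|\,\psi_\alpha\ne1\}.$$
For $\alpha\in\Sigma$, weak approximation shows that $\psi_\alpha$ is non-trivial on $K_\q^\times$ for infinitely many primes $\q$. For each such $\q$ there is some $b\in K_\q^\times$ with $v_\q(b)<0$ and $\psi_\alpha(b)\ne1$.\\

{\bf Definition:} For such $\q$ and $b$ we call $y=x_{-\alpha}(b)\in G(K_\q)$ a {\it test element} for $\alpha$ at $\q$, and we put
$$(\delta_yf)(x)=\frac{f(yx)-f(x)}{\psi_\alpha(b)^{-1}-1}.$$
We let $\WW$ be the space of those functions of type $\psi$ which have a decomposition as in (\ref{split}) for all $\alpha\in\Sigma$.

\begin{lem}\label{proj} (a) For $f\in\WW$ and $\alpha\in\Sigma$ the decomposition is unique. We write it as $f=p_\alpha f+p_{-\alpha}f$. If $y$ is a test element for $\alpha$ at a prime outside the support of $x$, then
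$$(p_\alpha f)(x)=(\delta_yf)(x).$$
(b) The $p_\alpha$ with $\alpha\in\Sigma$ are commuting idempotent endomorphisms of $\WW$.
\end{lem}

{\sc Proof:} (a) Let $f=f'+f''$ be a decomposition and let $y=x_{-\alpha}(b)$. We have
$$\mat{1}{0}{b}{1}=\mat{b^{-1}}{1}{0}{b}\mat{0}{-1}{1}{b^{-1}},$$
and the last factor fixes $x$. Thus $f'(yx)=\psi_\alpha(b)^{-1}f'(x)$, whereas $f''(yx)=f''(x)$. This gives $(\delta_yf)(x)=f'(x)$.

(b) Let $\alpha,\beta\in\Sigma$ and $f\in\WW$. Given $x$, choose test elements $y$ for $\alpha$ and $z$ for $\beta$ at two different primes outside the support of $x$. By (a),
$$(\delta_zp_\alpha f)(x)=(\delta_z\delta_yf)(x)=(\delta_yp_\beta f)(x).$$
The left side does not involve $y$ and the right side does not involve $z$. So the common value $f_1(x)$ depends on neither.

Let $g\in T(\Af)U_\beta(\Af)$. To compare $f_1(gx)$ with $f_1(x)$, take $y$ at a prime $\q$ outside the support of $x$ such that $g_\q$ is integral and $\psi$ is trivial on $T(\widehat R_\q)$. We may then replace $g_\q$ by $1$, after which $g$ commutes with $y$. It follows that $f_1$, like $p_\beta f$, is of type $\psi$ and $U_\beta(\Af)$-invariant. In the same way, $(p_\alpha f-f_1)(x)=(\delta_yp_{-\beta}f)(x)$ shows that $p_\alpha f-f_1$ is $U_{-\beta}(\Af)$-invariant. Hence $p_\alpha f\in\WW$ and $p_\beta p_\alpha f=f_1$. By symmetry this equals $p_\alpha p_\beta f$. Idempotency follows from uniqueness.\hfill$\Box$\\

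Let $D$ run through the subsets of $\Sigma$ containing exactly one root from each pair $\pm\alpha$ in $\Sigma$. By Lemma \ref{proj},
$$F^\psi=\sum_DF^\psi_D,\qquad F^\psi_D=\Big(\prod_{\alpha\in D}p_\alpha\Big)F^\psi,$$
and $F_D^\psi$ is $U_\alpha(\Af)$-invariant for all $\alpha\in D$. The whole construction is linear in $\phi$. For $w\in W$, formula (\ref{sign}) and uniqueness imply
\begin{gather}F^{w\psi}_{wD}(wx)=(-1)^{\ell(w)}F^\psi_D(x).\label{weyl}\end{gather}
If $\alpha\notin\Sigma$ then $s_\alpha\psi=\psi$, and hence $s_\alpha\Sigma=\Sigma$.

We shall use the following standard fact. Over a field of characteristic zero, the group generated by the points of $U_\beta$ and $U_\gamma$ contains the points of $U_{\beta+\gamma}$ whenever $\beta+\gamma$ is a root. Indeed, it is the exponential of the nilpotent $\Q$-Lie algebra generated by the two root spaces.

\begin{lem}\label{alter} Let $D$ be as above and let $\alpha\in\Phi$.\\
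(a) If $\alpha\in\Sigma$ or $s_\alpha D\ne D$, then $F^\psi_D$ is invariant under $U_\alpha(\Af)$ or under $U_{-\alpha}(\Af)$.\\
(b) If $\alpha\notin\Sigma$ and $s_\alpha D=D$, then $F_D^\psi(o)=0$, and for all $S$, all $x\in X_S$ and all $b\in K_S^\times$ we have
$$F^\psi_D(x)=F^\psi_D(x_\alpha(b)x)+F^\psi_D(x_{-\alpha}(b^{-1})x).$$
\end{lem}

{\sc Proof:} Write $f=F^\psi_D$. For $\alpha\in\Sigma$ there is nothing to prove, so let $\alpha\notin\Sigma$.

{\it Step 1.} Given $S$, choose one test element for each root in $D$, at distinct primes outside $S$. Let $\delta$ be the product of the corresponding operators. By Lemma \ref{proj} we have $f=\delta F^\psi$ on $X_S$. As $\delta$ commutes with $G(K_S)$, applying it to (\ref{split}) gives
\begin{gather}f=f_++f_-\quad\mbox{on }X_S,\qquad f_\pm\mbox{ invariant under }\alpha^\vee(K_S^\times)U_{\pm\alpha}(K_S).\label{loc}\end{gather}

{\it Step 2.} Suppose $s_\alpha D\ne D$. Choose $\beta\in D$ with $s_\alpha\beta\notin D$. Then $\gamma=-s_\alpha\beta$ lies in $D$, and $\gamma=-\beta+m\alpha$ with $m\ne0$. Replacing $\alpha$ by $-\alpha$ if necessary, we assume $m>0$.

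We claim that $f(ux)=f(x)$ for all $x\in X$, all primes $\p$ and all $u\in U_\alpha(K_\p)$. This will prove (a). Choose $\q\ne\p$ such that $\psi_\beta$ is non-trivial on $K_\q^\times$, and let $S$ be any finite set containing $\p$ and $\q$. On $X_S$ consider the function
$$f_u(x)=f(ux)-f(x)=f_-(ux)-f_-(x).$$
The first expression shows that $f_u$ is invariant under $U_\beta(K_\q)$ and $U_\gamma(K_\q)$, and that $T(K_\q)$ acts on it through $\psi$. The second shows that it is invariant under $U_{-\alpha}(K_\q)$. Running down the root string $\gamma,\gamma-\alpha,\ldots,\gamma-m\alpha=-\beta$, we see that $f_u$ is invariant under $U_{-\beta}(K_\q)$ as well. So it is invariant under $\beta^\vee(K_\q^\times)$. By our choice of $\q$ this forces $f_u=0$.

{\it Step 3.} Suppose $s_\alpha D=D$. Then $f(n_\alpha x)=-f(x)$ by (\ref{weyl}), and in particular $f(o)=0$. On $X_S$ put
$$f_0(x)=\tfrac12\big(f_+(x)-f_-(n_\alpha x)\big).$$
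This function is invariant under the group $B'=\alpha^\vee(K_S^\times)U_\alpha(K_S)$. From (\ref{loc}) and $n_\alpha^2=\alpha^\vee(-1)$ we get $f(x)=f_0(x)-f_0(n_\alpha x)$. Therefore
\begin{align*}f(x_\alpha(b)x)&=f_0(x)-f_0(n_\alpha x_\alpha(b)x),\\
f(x_{-\alpha}(b^{-1})x)&=f_0(x_{-\alpha}(b^{-1})x)-f_0(n_\alpha x).\end{align*}
Comparing bottom rows in $\SL_2$ shows $x_{-\alpha}(b^{-1})\in B'n_\alpha x_\alpha(b)$. So the two lines add up to $f(x)$.\hfill$\Box$\\

\begin{pro}\label{value} Suppose $F^\psi_D\ne0$.\\
(a) We have $F^\psi_D(o)\ne0$. In particular, $\psi$ is trivial on $T(\widehat R)$.\\
(b) There is a system of positive roots $\Psi$ in $\Phi$ such that $D=\Psi\cap\Sigma$ and such that the simple roots of $\Psi$ belong to $\Sigma$.
\end{pro}

{\sc Proof:} (a) Write $f=F^\psi_D$ and assume $f(o)=0$. We show that $f$ vanishes on every $X_S$, by induction on $|S|$. Let $S=S'\cup\{\p\}$ with $\p\notin S'$, and let $f$ vanish on $X_{S'}$. Apply Proposition \ref{fold} to the field $K_\p$ with $\Lambda=K_\p^\times$. We prove by induction on $l$ that $f(gx')=0$ for all $g\in\Omega_l$ and all $x'\in X_{S'}$.

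For $l=0$ this holds because $\Omega_0\subset T(K_\p)G(\widehat R_\p)$ and $f$ is of type $\psi$. For $g\in\Omega_l-\Omega_{l-1}$ take $\beta$ and $b$ as in Proposition \ref{fold}. View $b$ as an element of $K_S^\times$, with component $1$ at the primes in $S'$. Then both $x_\beta(b)gx'$ and $x_{-\beta}(b^{-1})gx'$ lie in $\Omega_{l-1}X_{S'}$, where $f$ vanishes. Either case of Lemma \ref{alter}, applied to $\beta$, gives $f(gx')=0$.

(b) By (a), case (b) of Lemma \ref{alter} does not occur for any root. So the set $\Theta$ of roots $\alpha$ for which $f$ is $U_\alpha(\Af)$-invariant satisfies $\Theta\cup-\Theta=\Phi$. It is closed, by the standard fact above. Hence it contains a positive system $\Psi$ (\cite{bou}, Ch.~VI, \S1.7). For $\alpha\in D$ we have $-\alpha\notin\Theta$, by the uniqueness in Lemma \ref{proj}(a). Thus $D=\Psi\cap\Sigma$. If a simple root $\alpha$ of $\Psi$ were not in $\Sigma$, then $s_\alpha$ would preserve both $\Psi-\{\alpha\}$ and $\Sigma$, hence $D$. This is the excluded case.\hfill$\Box$\\

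\begin{satz}\label{upper} If $K$ is not imaginary quadratic, then $\dim H^\nu(G(R),\Q)=(h-1)^r$.
\end{satz}

{\sc Proof:} The case $K=\Q$ is covered by Corollary \ref{coinv}(a). In all other cases $R^\times$ is infinite. Let $\Xi$ be the set of those $\psi$ which are trivial on $T(\widehat R)$ and satisfy $\Delta\subset\Sigma_\psi$. Giving such a $\psi$ amounts to giving a non-trivial character $\psi_\alpha$ of $C$ for each $\alpha\in\Delta$. Hence $|\Xi|=(h-1)^r$. Consider the linear map
$${\rm Hom}(\St_{G(R)},\C)\longrightarrow\C^{\,\Xi},\qquad\phi\mapsto\big(F^\psi_{\Phi^+\cap\Sigma_\psi}(o)\big)_{\psi\in\Xi}.$$
If $\phi\ne0$ then $F^\psi_D\ne0$ for some pair $(\psi,D)$. By (\ref{weyl}) we may replace this pair by a $W$-conjugate, and so assume that the system $\Psi$ in Proposition \ref{value} is $\Phi^+$. That proposition then says that $\psi\in\Xi$ and that the $\psi$-coordinate of the image of $\phi$ is non-zero. So our map is injective. We conclude with Proposition \ref{lower} and (\ref{dual}).\hfill$\Box$\\

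{\bf Question:} Can the relations between integral apartment classes also be found by inverting one small prime at a time? For $R=\Z$, such a presentation of $\St$ would give access to $H^{\nu-1}(G(\Z),\Q)$ in all types.

\end{document}
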